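\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{nota}[theo]{Notation}
\numberwithin{equation}{section}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\dive}{div}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\one}{\mathbf 1_\Omega}
\newcommand{\les}{\lesssim}
\newcommand{\av}[1]{\langle #1\rangle}

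\title[Non-uniqueness for gravity-capillary waves]{Non-uniqueness and anomalous dissipation for the gravity-capillary waves system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that uniqueness fails for irrotational water waves with surface tension, in a H\"older class lying above the scaling of the equations. Every smooth periodic two-dimensional solution in deep water, still water included, can be continued in uncountably many ways as a weak solution with $(\eta,\psi)\in C^{1+\beta}\times C^{\frac12+\beta}$, $\beta=1/50$. The surface remains a graph, the flow remains potential, and mass and momentum are balanced exactly. There are weak solutions in this class that lose all their energy in finite time, and the energy inequality does not restore uniqueness. In the other direction, the energy is conserved in every dimension when $\beta>1/2$. The construction is a convex integration in which errors are cancelled by the Stokes drift and the radiation stress of shorter capillary waves.
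\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider an irrotational perfect fluid moving under gravity and surface tension, and ask how much regularity is needed for the initial state to determine the motion. The answers known so far are sufficient conditions. Let $\eta$ be the elevation of the free surface, $d$ its dimension, and $\psi$ the trace of the velocity potential. Alazard-Burq-Zuily \cite{ABZ} solved the Cauchy problem in $H^{s+\frac12}\times H^s$ for $s>2+d/2$, where the velocity is Lipschitz. De Poyferr\'e-Nguyen \cite{PN1} extended the underlying paradifferential reduction to $s>3/2+d/2$, and Strichartz estimates then gave solutions with non-Lipschitz initial velocity \cite{PN2,Ng,Ai}. For $d=1$, Wan \cite{Wan} reached $s>2$ by normal forms, under a smallness condition.

The equations make sense far below these thresholds. Without gravity they are invariant under $(\eta,\psi)\mapsto(\lambda^{-1}\eta,\lambda^{-1/2}\psi)(\lambda^{3/2}t,\lambda x)$. This singles out the H\"older scale
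\[
\cZ^\beta=C^{1+\beta}\times C^{\frac12+\beta},
\]
which is critical for $\beta=0$. When $\beta>0$ the energy is finite, the normal is continuous, and the surface flattens at small scales. We show that for small $\beta>0$ the system nevertheless determines neither the motion nor the energy.

\subsection{The Zakharov/Craig-Sulem formulation and weak solutions}
Let $\T=\R/2\pi\mathbb Z$ and $g\ge0$. The fluid occupies $\Omega_t=\{(x,y)\in\T^d\times\R:y<\eta(t,x)\}$. Its boundary $\Sigma_t$ has outer normal $n$. Let $\phi$ be the harmonic extension of $\psi$ with $u=\nabla_{x,y}\phi\in L^2(\Omega_t)$, and let $G(\eta)\psi=\sqrt{1+|\nabla\eta|^2}\,\partial_n\phi$. With surface tension equal to one, the system reads \cite{Za,CS}
\begin{equation}\label{ww}
\partial_t\eta=G(\eta)\psi,\qquad \partial_t\psi+g\eta+H(\eta)+\cN(\eta,\psi)=0,
\end{equation}
where
\[
H(\eta)=-\dive\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}},\qquad
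\cN=\frac12|\nabla\psi|^2-\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)}.
\]
It is Hamiltonian, with energy
\[
\cH=\int_{\T^d}\Big(\frac12\psi G(\eta)\psi+\frac g2\eta^2+\sqrt{1+|\nabla\eta|^2}-1\Big)dx .
\]
For rough surfaces, \eqref{ww} in the sense of distributions expresses only the balance of mass and of vertical momentum. We require the full balance laws.

\begin{defi}\label{def:weak}
A pair $(\eta,\psi)\in C(I;C^1\times H^{1/2})$ is a \emph{weak solution} if, in the sense of distributions in $(t,x,y)$,
\begin{gather}
\partial_t\one+\dive(\one u)=0,\label{mass}\\
\partial_t(\one u)+\dive(\one u\otimes u)+\nabla P+g\one e_y=\dive\big((\mathrm{Id}-n\otimes n)\delta_\Sigma\big),\label{momentum}
\end{gather}
where $P=-\partial_t(\one\phi)-\dive(\one\phi u)+\one(\frac12|u|^2-gy)$ is Bernoulli's pressure.
\end{defi}

Smooth weak solutions are exactly the smooth solutions of \eqref{ww}. Every weak solution solves \eqref{ww} in the sense of distributions (Lemma \ref{lem:ZCS}). The notion is invariant under the time reversal $(\eta,\psi)(t)\mapsto(\eta,-\psi)(-t)$.

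\subsection{Main results}
Our first result says that every smooth solution branches.

\begin{theo}\label{thm:branch}
Let $d=1$, $\beta=1/50$ and $\varepsilon>0$. Let $(\eta^0,\psi^0)$ be a $C^\infty$ solution of \eqref{ww} near $t=0$. Then there are $T>0$ and uncountably many weak solutions $(\eta,\psi)\in C([-T,T];\cZ^\beta)$ such that
\begin{enumerate}
\item $(\eta,\psi)=(\eta^0,\psi^0)$ for $t\le0$;
\item $\|(\eta-\eta^0,\psi-\psi^0)(t)\|_{\cZ^\beta}\le\varepsilon$ for $|t|\le T$;
\item $\eta(t)\notin C^{1+2\beta}$ for every $t\in(0,T]$.
\end{enumerate}
\end{theo}

The next two results concern the energy.

\begin{theo}\label{thm:diss}
Let $d=1$ and $\beta=1/50$.
\begin{enumerate}
\item There are $T>0$ and a weak solution in $C([-T,\infty);\cZ^\beta)$ with $\cH(t)>0$ for $t<0$ and $\eta=\psi=0$ for $t\ge0$.
\item There are $T'>0$ and a datum in $\cZ^\beta$ from which issue uncountably many weak solutions in $C([0,T'];\cZ^\beta)$, all satisfying $\cH(t)\le\cH(0)$ on $[0,T']$ and $\cH(T')<\frac12\cH(0)$.
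\end{enumerate}
\end{theo}

\begin{theo}\label{thm:cons}
Let $d\ge1$ and $\beta\in(\frac12,1)$. Every weak solution in $C(I;\cZ^\beta)$ has constant energy.
\end{theo}

\begin{rema}
\begin{enumerate}
\item A weak solution for $d=1$ is also one for $d\ge2$, constant in the other horizontal variables. Hence Theorem \ref{thm:diss} holds in every dimension. So does Theorem \ref{thm:branch}, when $(\eta^0,\psi^0)$ depends on one horizontal variable.
\item There is no conflict with the Cauchy theory, since the Sobolev index of our solutions is close to $s=\frac12+\beta$.
\item We do not determine the sharp exponent: the range $1/50<\beta\le1/2$ remains open. The construction is local in time, and we do not claim that the energy in Theorem \ref{thm:diss} is monotone.
\end{enumerate}
\end{rema}

Craig-Wayne \cite[Problem 3]{CW} asked which a priori H\"older bounds force a solution with smooth data to remain smooth. De Poyferr\'e-Nguyen \cite[Corollary 1.5]{PN1} posed this question for distributional solutions on $\R^d$, and proved that a bound on $(\eta,\nabla\psi)$ in $C_*^{\frac52+}\times C^1_*$ suffices. Theorem \ref{thm:branch} gives a negative answer for periodic distributional solutions at the level $\cZ^{1/50}$, for every smooth two-dimensional datum. In particular the scaling does not predict the answer. At the critical level, self-similar solutions forming a corner were recently found in \cite{CCGGP}.

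Theorems \ref{thm:diss} and \ref{thm:cons} form a dichotomy of Onsager type. The theory of capillary wave turbulence \cite{ZF} postulates a flux of energy to arbitrarily small scales, and Theorem \ref{thm:diss} exhibits such a flux in the exact inviscid system. For the Euler equations without boundary, the corresponding results are due to Constantin-E-Titi \cite{CET}, De Lellis-Sz\'ekelyhidi \cite{DS} and Isett \cite{Is}. Convex integration has also been used for unstable interfaces \cite{CCF,MS}, where it replaces the interface by a turbulent zone. Here there is no such zone and no vorticity, and the velocity is harmonic inside the fluid. For semilinear dispersive equations, non-uniqueness was obtained in \cite{Ch,GMPR,Pe} for solutions so rough that the nonlinearity needs a generalized meaning. We know of no earlier example of non-uniqueness, or of anomalous dissipation, for irrotational water waves with a $C^1$ surface.

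Let us outline the construction. A train of capillary waves of slope $a$ and wavenumber $\lambda$ acts on longer scales through a mass flux $M\sim a^2\lambda^{-1/2}$ and a momentum flux $S\sim a^2$. These are the Stokes drift and the radiation stress \cite{LS,Wh}. With waves running in both directions, they can be prescribed independently. If $M$ and $S$ are treated as unknowns, the linearized system becomes underdetermined, and it has a causal right inverse with no loss of derivatives. Prescribing $M$ and $S$ violates the transport equation for the amplitude of the train. This leaves a small error at frequency $\lambda$, which is handed to the next, shorter, train. All scales are determined at once by a fixed point argument.

Cancelling an error by the mean effect of faster oscillations is the idea of Nash \cite{Na1} and De Lellis-Sz\'ekelyhidi \cite{DS}. Adding oscillations to make a linearized operator surjective recalls Nash's free maps \cite{Na2}. The wave trains are built by Whitham's modulation method \cite{Wh}, in the conformal variables of \cite{DKSZ,IT}.

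Section \ref{s:form} puts the system in conservation form. Section \ref{s:lin} contains the linear estimates and Section \ref{s:waves} the construction of one wave train. Theorems \ref{thm:branch} and \ref{thm:diss} are proved in Section \ref{s:fix}, and Theorem \ref{thm:cons} in Section \ref{s:cons}. Standard tools are collected in Appendix \ref{s:app}.

\section{The system in conservation form}\label{s:form}

\subsection{Residuals of a smooth motion}
Let $(\eta,\psi)$ be smooth but not necessarily a solution. Let $\mathsf k$ be the normal velocity of $\Sigma$ minus $u\cdot n$, and let $\mathsf p=-\partial_t\phi-\frac12|u|^2-gy$. For smooth $f$,
\[
\partial_t(\one f)+\dive(\one fu)=\one(\partial_tf+u\cdot\nabla f)+f\,\mathsf k\,\delta_\Sigma .
\]
In particular $P=\one\mathsf p-\psi\mathsf k\delta_\Sigma$. Moreover $\partial_tu+u\cdot\nabla u+\nabla\mathsf p=-ge_y$ in $\Omega$, and the right side of \eqref{momentum} equals $-Hn\delta_\Sigma$. Multiply that right side by a function $\sigma(t)$. Then the residuals (left side minus right side) of \eqref{mass} and \eqref{momentum}, tested against a function $\Theta$ and a vector field $\Xi$, are
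\begin{equation}\label{residuals}
\iint\mathsf k\,\Theta\,d\Sigma\,dt,\qquad
\iint\Big(\big[(\sigma H-\mathsf p)n+\mathsf ku\big]\cdot\Xi+\psi\,\mathsf k\dive\Xi\Big)d\Sigma\,dt .
\end{equation}

Every term of \eqref{mass}--\eqref{momentum} depends continuously on $(\eta,\psi)\in C(I;C^1\times H^{1/2})$. Indeed, flattening the surface and using the energy estimate shows that $\one\phi$ and $\one u$ do so in $L^2_{loc}$.

\begin{lemm}\label{lem:ZCS}
A weak solution solves \eqref{ww} in the sense of distributions, where
\[
\int\cN\,\Theta\,dx:=\int_\Omega\tfrac12|u|^2\dive\Xi-u\otimes u:\nabla\Xi,\qquad \Xi=\Theta(t,x)\chi(y)e_y,
\]
and $\chi\in C_c^\infty$ equals $1$ near the range of $\eta$. This definition of $\cN$ is the classical one when $u$ is continuous up to $\Sigma$.
\end{lemm}

\begin{proof}
The last assertion is the divergence theorem for $\frac12|u|^2\Xi-(u\cdot\Xi)u$. For smooth pairs and $\sigma=1$, take the test functions $\Theta\chi$ and $\Xi$ in \eqref{residuals}. The residuals become $\iint(\partial_t\eta-G(\eta)\psi)\Theta$ and $\iint(\partial_t\psi+g\eta+H+\cN)\Theta$. These identities extend by density to $C(I;C^1\times H^{1/2})$.
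\end{proof}

\subsection{Conformal variables}
From here to the end of Section \ref{s:fix} we take $d=1$ and identify $\R^2$ with $\mathbb C$. A function of $\alpha\in\T$ is called \emph{holomorphic} if its Fourier coefficients vanish for $k>0$. For real $f$, the function $\Pi f=\hat f(0)+2\sum_{k<0}\hat f(k)e^{ik\alpha}$ is holomorphic and has real part $f$.

A \emph{state} is a pair $U=(Z,Q)$ of functions of $(t,\alpha)$ such that $Z-\alpha$ and $Q$ are holomorphic and $\RE Z_\alpha>0$. Then $1/Z_\alpha$ is holomorphic, and $Z$ extends to a conformal map from the lower half plane onto the region below a graph. The state describes the motion
\[
\eta(t,\RE Z)=\IM Z,\qquad\psi(t,\RE Z)=\RE Q .
\]
We write
\[
J=|Z_\alpha|,\quad\tau=Z_\alpha/J,\quad\varphi=\RE Q,\quad u=\overline{Q_\alpha/Z_\alpha},\quad c=\RE\frac{Z_t-u}{Z_\alpha},
\]
and $\{f,h\}=f_th_\alpha-f_\alpha h_t=\partial_t(fh_\alpha)-\partial_\alpha(fh_t)$. Define $\cE_\sigma=(\cK,\cD_\sigma)$ by
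\begin{equation}\label{KD}
\begin{aligned}
\cK(U)&=\IM(Z_t\bar Z_\alpha+Q_\alpha),\\
\cD_\sigma(U)&=i\{\varphi,Z\}+\tfrac i2\,\overline{Q_\alpha^2/Z_\alpha}-\sigma\tau_\alpha+igZ_\alpha\IM Z .
\end{aligned}
\end{equation}

\begin{lemm}\label{lem:conf}
For a smooth state, $\cK\,d\alpha=\mathsf k\,d\Sigma$ and $\cD_\sigma\,d\alpha=[(\sigma H-\mathsf p)n+\mathsf ku]\,d\Sigma$. In particular
\begin{equation}\label{noether}
\RE(\cD_\sigma\bar Z_\alpha)=\varphi_\alpha\cK .
\end{equation}
\end{lemm}

\begin{proof}
Since $n=i\tau$, we have $J\mathsf k=\IM((Z_t-u)\bar Z_\alpha)=\cK$. Thus $Z_t=u+(c+i\mathsf k/J)Z_\alpha$. Using $\varphi_\alpha u-\frac12|u|^2Z_\alpha=\frac12u\bar Q_\alpha$, we get
\[
\{\varphi,Z\}+\tfrac12u\bar Q_\alpha=\big(\varphi_t-c\varphi_\alpha-\tfrac12|u|^2-i\varphi_\alpha\mathsf k/J\big)Z_\alpha .
\]
It remains to insert $\partial_t\phi=\varphi_t-c\varphi_\alpha-|u|^2-\mathsf k\,u\cdot n$, $\varphi_\alpha=Ju\cdot\tau$ and $\tau_\alpha=-JHn$.
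\end{proof}

The derivative of $\cE_\sigma$ in a holomorphic direction $V=(W,R)$ is
\begin{equation}\label{linearized}
\begin{aligned}
\cK'(U)V&=\IM(\{W,\bar Z\}+R_\alpha),\\
\cD'_\sigma(U)V&=i\{\RE R,Z\}+i\{\varphi,W\}+i\,\overline{\big(\bar uR_\alpha-\tfrac12\bar u^2W_\alpha\big)}\\
&\quad-i\sigma\partial_\alpha\big(\tau\IM(W_\alpha/Z_\alpha)\big)+ig(Z_\alpha\IM W+W_\alpha\IM Z).
\end{aligned}
\end{equation}
The mean effect of short waves with real mass flux $M$ and momentum flux $S$ will be
\begin{equation}\label{control}
\cC(U)(M,S)=\Big(M_\alpha,\ \partial_t(Z_\alpha M)+\partial_\alpha\big(\tau S+(2u-Z_t)M\big)\Big).
\end{equation}

\section{The linearized system with mean fluxes}\label{s:lin}

\subsection{Parameters and norms}
We fix
\[
\beta=0.02,\quad b=1.055,\quad\gamma=0.09,\quad\kappa=10^{-4},\quad\delta=10^{-6},\quad N=1/\delta,\quad p=3/\delta .
\]
Each of the following inequalities holds with a margin of at least $3\kappa$:
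\begin{align}
b\gamma&<(b+1)\beta+b-1,\tag{P1}\\
b\gamma+\tfrac{b-1}4&<(2b+1)\beta+b-1,\tag{P2}\\
\tfrac b2+2b\beta&<\tfrac1{2b}+\gamma+\tfrac{b-1}{4b},\tag{P3}\\
\tfrac{b-1}2+(2b+1)\beta&<\gamma,\tag{P4}\\
\beta&<\tfrac{b-1}2,\tag{P5}\\
(b-1)(\gamma+\tfrac14)&<\beta.\tag{P6}
\end{align}
For a large number $\lambda_0$, put
\[
\lambda_q=\lambda_0^{b^q},\qquad\mu_q=\lambda_q^{1+\delta},\qquad a_q=\lambda_q^{-\beta-\delta},\qquad T=\mu_0^{-3/2}.
\]

\begin{nota}
Implicit constants may depend on the given smooth solution, on $g$, and on fixed numbers and cut-offs. They never depend on $\lambda_0$ or $q$. The symbol $o(1)$ refers to $\lambda_0\to\infty$. An exponent $x+$ stands for $x+C\delta$ with $C\le20$; such losses are absorbed by the margins above.

We write $\partial^j=\partial_t^{j_0}\partial_\alpha^{j_1}$ and $|j|=\frac32j_0+j_1$. We say that $f=O_\nu(K)$ if $\|\partial^jf\|_\infty\le C_jK\nu^{|j|}$ for all $j$. The anisotropic Littlewood-Paley blocks $\Delta_\nu$, $\nu\in\mu_02^{\mathbb N}$, and the causal mollifiers $P_\nu$ are defined in Appendix \ref{s:app}. An operation is \emph{causal} if, for each $t_1$, its output on $\{t<t_1\}$ depends only on its input on $\{t<t_1\}$.
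\end{nota}

Errors will be concentrated near the frequencies $\lambda_q$, and we measure them with a weight that peaks there:
\[
F=\sum_{q\ge1}F_q,\qquad F_q(\nu)=\lambda_q^{-\gamma}\min\big\{(\nu/\lambda_q)^{1/4},(\lambda_q/\nu)^N\big\},\qquad\underline F_q=F_q(\lambda_{q-1}).
\]
Thus $\underline F_q=\lambda_{q-1}^{-b\gamma-(b-1)/4}$. We have $F\approx F_{q-1}+F_q$ on $[\lambda_{q-1},\lambda_q]$, with $F_0=0$, and $F\approx F_q$ on $[\mu_{q-1},\lambda_q]$. It follows that for $\mu_0\le\nu\le\nu'$,
\begin{gather}
\nu^{-1/4}\les F(\nu)\les\nu^{-\gamma},\qquad F(\nu)\ge\underline F_q\ \text{ if }\nu\le\lambda_q,\label{F1}\\
(\nu/\nu')^NF(\nu)\le F(\nu')\les\nu'^{\,\beta-2\kappa}F(\nu).\label{F2}
\end{gather}
For the last inequality, note that $F_q(\nu')/\underline F_q\le\nu'^{\,(b-1)/(4b)}$ on $[\lambda_{q-1},\lambda_q]$ and use (P6).

Let $\cX^s$ be the space of distributions on $\R\times\T$ with finite norm
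\[
\|f\|_s=\sup_\nu\ \nu^sF(\nu)^{-1}\|\Delta_\nu f\|_{L^p}.
\]
Residuals are measured in $\cY=\cX^{-1/2}\times\cX^{-1}$, the first component being real. We call $e=\frac12$ and $e=1$ the \emph{orders} of the two components. By \eqref{F1},
\begin{equation}\label{LpY}
\|f\|_\cY\les\mu_0^{-1/4}\|f\|_{L^p}.
\end{equation}

Let $U^0$ be a smooth state describing $(\eta^0,\psi^0)$, given by the normalized Riemann map. Let $U^*=U^0(0)$, regarded as independent of time. We replace $U^0(t)$ by $U^0(T\mathsf t(t/T))$, where $\mathsf t$ is bounded with all its derivatives and $\mathsf t(t)=t$ for $|t|\le5$. Then
\begin{equation}\label{U0}
U^0-U^*=O_{\mu_0}(T),\qquad\cE_1(U^0)=0\ \text{ for }|t|\le5T .
\end{equation}

\begin{defi}
A smooth state $U$ is a \emph{background at scale $\lambda$} if for all $\nu$
\begin{equation}\label{background}
\nu\|\Delta_\nu(Z-Z^*)\|_\infty+\nu^{1/2}\|\Delta_\nu(Q-Q^*)\|_\infty\le\nu^{-\beta}(1\wedge\lambda/\nu)^{10N}.
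\end{equation}
\end{defi}

This bound gives $|Z_\alpha-Z^*_\alpha|\les\mu_0^{-\beta}$. Hence it implies $\RE Z_\alpha\gtrsim1$ when $\lambda_0$ is large.

\subsection{A causal parametrix}

\begin{lemm}\label{lem:param}
There are causal linear maps $f\mapsto(v,M,S)$ and $f\mapsto\mathcal Lf$, defined for $f\in\cY$ supported in $[0,4T]$ and continuous in the sense of distributions, with the following properties. The pair $v=(W^c,R^c)$ is holomorphic, $M$ and $S$ are real, all outputs are supported in $[0,2T]$, and
\begin{gather*}
\|W^c\|_1+\|R^c\|_{1/2}+\|M\|_{1/2}+\|S\|_0+\mu_0^{1/2}\|\mathcal Lf\|_\cY\les\|f\|_\cY,\\
\cE_1'(U^*)v+\cC(U^*)(M,S)=f+\mathcal Lf\quad\text{for }t<T .
\end{gather*}
\end{lemm}

\begin{proof}
We drop the stars. Let $\ell$ be arc length, so that $\partial_\alpha=J\partial_\ell$. We look for $W^c=iZ_\alpha\Pi(Y/J)$ and $R^c=\Pi\Psi$ with $Y,\Psi$ real. Since $Z_t=\varphi_t=0$, formulas \eqref{linearized} and \eqref{control} show that $\cE_1'v+\cC(M,S)$ equals
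\[
\Big(J(Y_t-|D_\ell|\Psi+M_\ell),\ Z_\alpha\big(M_t+S_\ell+i(\Psi_t-Y_{\ell\ell})\big)\Big)
\]
plus a remainder, which will be $\mathcal Lf$.

The first component of the remainder is $(J|D_\ell|-|D_\alpha|)\Psi$, and this operator has a smooth kernel. The second is a combination, with smooth coefficients, of $W^c$, $W^c_\alpha$, $W^c_t$, $R^c_\alpha$, their conjugates, and $Y,Y_\alpha,M,M_\alpha,S$. So the remainder is bounded in $\cX^{1/2}\times\cX^{-1/2}$ by the norms of $(v,M,S)$. This gains $\mu_0^{-1/2}$ in $\cY$.

For the principal part we choose
\[
S=2|D_\ell|Y+2|D_\ell|^{1/2}\Psi-3|D_\ell|^{-1/2}\partial_\ell M .
\]
Put $\mathbf x=(Y,\Psi,M)$ and $\mathbf f=(f_1/J,\IM(f_2/Z_\alpha),\RE(f_2/Z_\alpha))$. We must solve $\partial_t\mathbf x=\mathbf B\mathbf x+\mathbf f$, where $\mathbf B$ has the symbol
\[
\begin{pmatrix}0&|k|&-ik\\-k^2&0&0\\-2ik|k|&-2ik|k|^{1/2}&-3|k|^{3/2}\end{pmatrix}.
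\]
Its characteristic polynomial is $(z+|k|^{3/2})^3$. Hence, with $\mathbf N=\mathbf B+|k|^{3/2}$,
\[
(z-\mathbf B)^{-1}=\sum_{l=0}^2\mathbf N^l(z+|k|^{3/2})^{-l-1}.
\]
Let $(s_1,s_2,s_3)=(1,\frac12,\frac12)$. For $l\ge1$, the $(i,j)$ entry of $\mathbf N^l$ is homogeneous in $k$ of the positive degree $\frac{3l}2+s_j-s_i$. Take $z=i\Omega+1/T$, where $\Omega$ is the time frequency. Then $|z+|k|^{3/2}|\approx\nu^{3/2}$ on the spectrum of every $\Delta_\nu$. By (A3) of the appendix, the $(i,j)$ entry of the resolvent maps $\cX^{s_j-3/2}$ to $\cX^{s_i}$. We set
\[
\mathbf x=\chi_0(t/T)e^{t/T}(\partial_t+1/T-\mathbf B)^{-1}\big(e^{-t/T}\chi_0(t/T)\mathbf f\big),
\]
where $\chi_0\in C_c^\infty(-2,2)$ equals $1$ on $[-1,1]$. This map is causal and solves the equation for $t<T$. The bounds follow from (A3) and (A4).
\end{proof}

Now let $\|f\|_\cY\le1$. We split the output of Lemma \ref{lem:param} into bands:
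\begin{equation}\label{bands}
v_q=(P_{\lambda_q}-P_{\lambda_{q-1}})v,\qquad(M_q,S_q)=(P_{\mu_q}-P_{\mu_{q-1}})(M,S),\qquad q\ge1,
\end{equation}
where the subtracted term is omitted for $q=1$. Then $v_q$ is supported in $[\lambda_q^{-3/2},3T]$ and $(M_q,S_q)$ in $[\mu_q^{-3/2},3T]$. By (A5), the band $w$ of a component lying in $\cX^s$ satisfies $\|\Delta_\nu w\|_p\les\nu^{-s}G_q(\nu)$, where, for any fixed $L\ge1$,
\[
G_q(\nu)=
\begin{cases}
F(\nu)(1\wedge\nu/\lambda_{q-1})^{2N}(1\wedge\lambda_q/\nu)^L&\text{for }v_q,\\
F(\nu)(1\wedge\nu/\mu_{q-1})^{2N}(1\wedge\mu_q/\nu)^L&\text{for }M_q,S_q .
\end{cases}
\]
In both cases $\sum_qG_q\les F$. From \eqref{F1} and \eqref{F2} we get, respectively,
\begin{align}
\sum_{\nu'\le\nu}G_q(\nu')&\les\lambda_{q-1}^{-\gamma}(1\wedge\nu/\lambda_{q-1})&&\text{for }v_q,\label{sumv}\\
\sum_{\nu'\le\nu}\nu'^{-1/2}G_q(\nu')&\les\mu_{q-1}^{-1/2}F_q(\mu_{q-1})(1\wedge\nu/\mu_{q-1})&&\text{for }M_q,S_q .\label{sumM}
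\end{align}
Bernstein's inequality then gives
\begin{equation}\label{MSsup}
\begin{gathered}
M_q=O_{\mu_q}\big(\lambda_q^{-\frac1{2b}-\gamma-\frac{b-1}{4b}+}\big),\\
\partial_\alpha M_q=O_{\mu_q}(\lambda_q^{\frac12-\gamma+}),\qquad S_q=O_{\mu_q}(\lambda_q^{-\gamma+}).
\end{gathered}
\end{equation}

\subsection{Paraproduct estimates}

\begin{prop}\label{prop:para}
Let $U$ be a background at scale $\lambda_q$ and let $\sigma(t)=1+O_{\mu_0}(\mu_0^{-\beta})$. Let $\mathcal B$ be the component of order $e$ of either
\[
\big(\cE'_\sigma(U)-\cE'_1(U^*)\big)v_q\qquad\text{or}\qquad\big(\cC(U)-\cC(U^*)\big)(M_q,S_q).
\]
Then $\|\Delta_\nu\mathcal B\|_p\le\nu^e\mathsf b_q(\nu)$, where the numbers $\mathsf b_q(\nu)$ do not depend on $U,\sigma,f$, and $\sum_q\mathsf b_q(\nu)\les\lambda_0^{-\kappa}F(\nu)$.
\end{prop}

\begin{proof}
\textbf{Step 1.} Say that $h$ is a coefficient of regularity $s'$ if
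\[
\|\Delta_\nu h\|_\infty\les\nu^{-s'-\beta}(1\wedge\lambda_q/\nu)^{N+1}.
\]
We claim that the following functions are coefficients, for any smooth function $\Gamma$:
\[
\begin{array}{c|c|c|c|c|c}
h&Z-Z^*&\varphi-\varphi^*&\sigma\Gamma(Z_\alpha)-\Gamma(Z^*_\alpha)&Z_t,\ u-u^*&u^2-u^{*2}\\\hline
s'&1&1/2&0&-1/2&-1
\end{array}
\]
For $Z-Z^*$, $\varphi-\varphi^*$ and $Z_t$ this is \eqref{background}. For the others and $\nu\ge\lambda_q$, it follows from \eqref{background} and the chain rule.

Let $\nu\le\lambda_q$. The function $\sigma\Gamma(Z_\alpha)-\Gamma(Z_\alpha^*)$ is $O(\mu_0^{-\beta})$ and is bounded in the space $\mathscr C^\beta$ of (A2), which gives the claim for it. Next, $\bar u=Q_\alpha\cdot Z_\alpha^{-1}$ is a product of holomorphic functions. Therefore $\Delta_\nu\bar u$ and $\Delta_\nu\bar u^2$ are unchanged if $Q_\alpha$ is smoothly truncated to spatial frequencies $|k|\les\nu$. The truncated function is $O(\nu^{1/2-\beta})$. This proves the claim.

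\textbf{Step 2.} By \eqref{linearized} and \eqref{control}, $\mathcal B$ is a finite sum of bilinear expressions $B(h,w)$. Here $h$ is a coefficient of regularity $s'$, and $w$ is the band of a function in $\cX^s$. We claim that
\begin{equation}\label{dyadic}
\|\Delta_\nu B(\Delta_{\nu_1}h,\Delta_{\nu_2}w)\|_p\les\nu^e\,\nu_1^{-\beta}(1\wedge\lambda_q/\nu_1)^{N+1}G_q(\nu_2),
\end{equation}
with the additional factor $\max(1,\nu_1/\nu_2)^{1/2}$ when $w=M_q$. We may assume $\nu\les\max(\nu_1,\nu_2)$. There are four kinds of terms.
\begin{itemize}
\item Brackets $\{h,w\}$, with $s,s'\in\{\frac12,1\}$ and $e=\frac52-s-s'$. If $\nu_1\le\nu_2$, write $\{h,w\}=\partial_\alpha(h_tw)-\partial_t(h_\alpha w)$. This produces the factor
\[
(\nu\nu_1^{3/2}+\nu^{3/2}\nu_1)\nu_1^{-s'}\nu_2^{-s}\les\nu^e,
\]
because $s+s'\ge\frac32$. The case $\nu_2\le\nu_1$ is symmetric.
\item Products $hw_\alpha$ of holomorphic functions, and their conjugates, with $s'=-s$ and $s\in\{\frac12,1\}$. Truncating $w$ as in Step 1 produces the factor $\min(\nu,\nu_2)(\nu_1/\nu_2)^s\les\nu$.
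\item The terms $\partial_\alpha(hw_\alpha)$ with $(s',s)=(0,1)$, the term $\partial_\alpha(hS_q)$ with $s'=0$, and the gravity terms. For these \eqref{dyadic} is immediate.
\item The terms $\partial_t(hM_q)$ with $s'=0$ and $\partial_\alpha(hM_q)$ with $s'=-\frac12$. They produce the factors $\nu^{3/2}\nu_2^{-1/2}$ and $\nu(\nu_1/\nu_2)^{1/2}$.
\end{itemize}

\textbf{Step 3.} We sum \eqref{dyadic} over $\nu_1,\nu_2,q$ and divide by $\nu^e$. The region $\nu_1\les\nu_2\approx\nu$ contributes $O(\mu_0^{-\beta}F(\nu))$. By \eqref{F2}, the region $\nu_1\approx\nu_2\gg\nu$ contributes
\[
\sum_{\nu_2\ge\nu}\nu_2^{-\beta}F(\nu_2)\les\mu_0^{-\kappa}F(\nu).
\]

There remains the region $\nu_2\ll\nu_1\approx\nu$. For $v_q$, \eqref{sumv} and (P6) bound its contribution by
\[
\lambda_{q-1}^{-\beta-\gamma}(1\wedge\nu/\lambda_{q-1})^{1/4}(1\wedge\lambda_q/\nu)^N\le\lambda_{q-1}^{-\kappa}F_q(\nu).
\]
For $M_q$ and $S_q$, \eqref{sumM} bounds it by
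\[
\nu^{\frac12-\beta}\mu_{q-1}^{-1/2}F_q(\mu_{q-1})(1\wedge\lambda_q/\nu)^{N+1}.
\]
The ratio of this quantity to $F_q(\nu)$ is largest at $\nu=\lambda_q$. There it equals $\lambda_q^{-\beta}(\lambda_q/\mu_{q-1})^{1/4}\le\lambda_q^{-\kappa}$, by (P6). Summing over $q$ concludes the proof.
\end{proof}

\section{Short waves on a rough background}\label{s:waves}

\subsection{Four-phase Stokes waves}
We need waves running in both directions, and two phases in each direction to allow for cut-offs. We look for $x_1,x_2>0>x_3,x_4$ such that $k_j^*=x_j^2$ and $\omega_j^*=x_j^3$ satisfy, for all $m\in\mathbb Z^4$ with $0<|m|_1\le100$,
\begin{equation}\label{nonres}
m\cdot k^*\ne0,\qquad(m\cdot\omega^*)^2\ne|m\cdot k^*|^3\ \text{ unless }|m|_1=1 .
\end{equation}
A generic choice works, because $(\sum m_jx_j^3)^2\pm(\sum m_jx_j^2)^3$ is a nonzero polynomial when $|m|_1\ge2$. To see this, look at the coefficient of $x_i^3x_j^3$ if $m_im_j\ne0$ for some $i\ne j$, and at that of $x_j^6$ otherwise.

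For functions of $\theta\in\T^4$, let $\av\cdot$ denote the mean, and put $f'=k\cdot\partial_\theta f$ and $\dot f=-\omega\cdot\partial_\theta f$. Given two such functions $w,r$, let $(\mathsf K,\mathsf D)$ be the expressions \eqref{KD} with $g=0$, evaluated at $Z=\alpha+w$, $Q=r$, $\theta=k\alpha-\omega t$.

\begin{lemm}\label{lem:stokes}
For $(k,\sigma)$ near $(k^*,1)$ and small $A\in\R^4$, there are a real vector $\omega$, polynomial in the $A_j^2$, and functions $w,r$, polynomial in the $A_je^{\pm i\theta_j}$, with the following properties. The coefficients are smooth in $(k,\sigma)$. Only harmonics $e^{im\cdot\theta}$ with $m\cdot k^*<0$ and $|m|_1\le100$ occur in $w$ and $r$. We have $(\mathsf K,\mathsf D)=O(|A|^{101})$, and up to terms of order $|A|^2$,
\[
\omega_j=\operatorname{sgn}(x_j)\sqrt{\sigma k_j^3},\qquad w=i\sum\frac{A_j}{k_j}e^{-i\theta_j},\qquad r=i\sum\frac{A_j\omega_j}{k_j^2}e^{-i\theta_j}.
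\]
The averages
\[
\mathsf m=-\tfrac12\IM\av{w\bar{\dot w}},\qquad\mathsf s=-i\av{\dot w\RE r}+\sigma\Big\langle1-\frac{1+w'}{|1+w'|}\Big\rangle
\]
are real analytic functions of the $A_j^2$. For every $z\in\mathbb C$,
\begin{gather}
\mathsf m=\sum\frac{\omega_jA_j^2}{2k_j^2}+O(|A|^4),\qquad\mathsf s=\frac{3\sigma}4\sum A_j^2+O(|A|^4),\label{ms}\\
i\av{w'\RE r}=\mathsf m+O(|A|^{101}),\qquad\av{\dot w\RE(zw)}=i\bar z\,\mathsf m .\label{impulse}
\end{gather}
\end{lemm}

\begin{proof}
By \eqref{noether}, it suffices to make $\mathsf K$ and $\mathsf B=\IM(\mathsf D(1+\bar w'))$ vanish to the stated order. We take $Y=\IM w$ to be a cosine series and $\Psi=\RE r$ a sine series. By the first condition in \eqref{nonres}, they determine $w$ and $r$. These have purely imaginary Fourier coefficients, so $\mathsf K$ is a sine series and $\mathsf B$ a cosine series. The linear parts of $\mathsf K$ and $\mathsf B$ are $\dot Y-|D|\Psi$ and $\dot\Psi-\sigma Y''$, where $|D|$ has symbol $|m\cdot k|$. They vanish on the terms of degree one written above.

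Suppose that $(\mathsf K,\mathsf B)=O(|A|^l)$ with $2\le l\le100$. We remove the terms of degree $l$, harmonic by harmonic.
\begin{itemize}
\item If $|m|_1\ge2$, we add terms of degree $l$ to $Y$ and $\Psi$. The determinant of the resulting system is $\sigma|m\cdot k|^3-(m\cdot\omega)^2$, which is nonzero by \eqref{nonres}.
\item If $m=\pm e_j$, the terms to be removed are $A_j$ times a polynomial in the $A_i^2$. We add $z_1A_j\sin\theta_j$ to $\Psi$ and $z_2$ to $\omega_j$. The coefficients of $A_j\sin\theta_j$ in $\mathsf K$ and of $A_j\cos\theta_j$ in $\mathsf B$ change by $z_2/k_j-k_jz_1$ and $-\omega_jz_2/k_j^2-\omega_jz_1$. This system is invertible.
\item If $m=0$, there is nothing to remove. Indeed $\av{\mathsf K}=0$ by parity. Also $\av{\mathsf D}=0$, because two terms of $\mathsf D$ are derivatives and the third contains only harmonics with $m\cdot k^*>0$. Since $\mathsf D=i\mathsf B+O(|A|^{l+1})$, we get $\av{\mathsf B}=O(|A|^{l+1})$.
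\end{itemize}

By parity, $\mathsf s$ and $i\av{w'\Psi}$ are real. The expansions \eqref{ms} follow from the terms of degree one. Let $\xi=\RE w$. Then $Y'=-|D|\xi$, $\mathsf m=\av{\xi\dot Y}$, and $|D|\Psi=\dot Y+\{Y,\xi\}-\mathsf K$. Since $\av{\xi\{Y,\xi\}}=\frac12\av{\{Y,\xi^2\}}=0$, we obtain
\[
i\av{w'\Psi}=-\av{Y'\Psi}=\av{\xi|D|\Psi}=\mathsf m-\av{\xi\mathsf K}.
\]
The last identity in \eqref{impulse} follows from $\av{w\dot w}=0$ and $\av{\bar w\dot w}=2i\mathsf m$.
\end{proof}

\subsection{Modulation}
In this subsection $q\ge1$ is fixed, and
\[
\lambda=\lambda_{q+1},\qquad\mu=\mu_q,\qquad a=a_{q+1},\qquad\epsilon=\mu^{1-\beta}/\lambda .
\]

\begin{prop}\label{prop:wave}
Let $U$ be a background at scale $\lambda_q$, let $(M_q,S_q)$ be as in \eqref{bands}, and let $\sigma(t)=1+O_{\mu_0}(\mu_0^{-\beta})$. Let $\zeta(t)=O_\mu(1)$ be nonnegative, supported in $[0,4T]$, and at least $1$ on $[\mu^{-3/2},3T]$. Then there is a holomorphic pair $V=(W,R)$, supported where $\zeta$ is, with the following properties.
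\begin{enumerate}
\item[(i)] $V$ depends causally on the data, and continuously in $C^\infty$. Moreover $W=O_\lambda(a\lambda^{-1})$ and $R=O_\lambda(a\lambda^{-1/2})$.
\item[(ii)] Uniformly in $t$,
\begin{align*}
\int|W_\alpha|^2d\alpha&=\tfrac43a^2\Big(\zeta^2\!\int J^{*2}+o(1)\Big),\\
\int\RE R\,|D|\RE R\,d\alpha&=\tfrac23a^2\Big(\zeta^2\!\int J^*+o(1)\Big).
\end{align*}
The frequencies $|k|<\lambda^{1-\delta}$ contribute $o(a^2)$ to the first integral.
\item[(iii)] If $\|\cK(U)-\cK(U^0)\|_{-1/2}\les1$, then
\[
\cE_\sigma(U+V)-\cE_\sigma(U)=\cC(U)(M_q,\ S_q+a^2\zeta^2)+\mathsf e,\qquad\|\mathsf e\|_\cY\les\lambda_q^{-\kappa}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
All errors below are supported in $[0,4T]$, so their $L^p$ norms are bounded by their sup norms. We call an error \emph{negligible} if its sup norm is $O(\lambda^{-1/2})$. By \eqref{LpY}, negligible errors may be included in $\mathsf e$.

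\textbf{Step 1. Smoothing the background.} By \eqref{background} and (A5), $\|\partial^j(U-P_\mu U)\|_\infty\les\mu^3\lambda_q^{-10}$ for $|j|\le3$. Given (i), replacing $U$ by $P_\mu U$ changes the identity in (iii) by a negligible error. From now on $U$ denotes the smoothed state. It satisfies
\begin{equation}\label{slowU}
Z_\alpha=O_\mu(1),\qquad Z_t,Q_\alpha,u,c=O_\mu(\mu^{\frac12-\beta}),\qquad Z_{\alpha\alpha},Q_t=O_\mu(\mu^{1-\beta}).
\end{equation}

Under the hypothesis of (iii), we have $\|\cK(U)-\cK(U^0)\|_\infty\les\mu^{\frac12-\gamma+}$. To see this for the unsmoothed state, use Bernstein's inequality and \eqref{F1} for $\nu\le\mu$, and \eqref{background} for $\nu>\mu$. Smoothing changes $\cK$ negligibly. The same difference is also $O_\mu(\mu^{1/2})$, so by interpolation it is $O_\mu(\mu^{\frac12-\gamma+})$. By \eqref{U0} and (P4), we conclude that on $[0,4T]$
\begin{equation}\label{kinematic}
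Z_t=u+cZ_\alpha+O_\mu(\lambda^{1/2}\epsilon).
\end{equation}
This is the only use of that hypothesis, and it plays no role in the definition of $V$.

\textbf{Step 2. Amplitudes and wavenumbers.} Write $h\in\cS$ if $h=O_\mu(1)$ and $h_\alpha=O_\mu(\mu^{1-\beta})$. This class is stable under products and smooth functions. It contains $J,\tau,\sigma,\zeta$, as well as $\lambda^{-1/2}u$ and $\lambda^{-1/2}c$, and these last two are $o(1)$. By (P5),
\[
\vartheta:=(\mu/\lambda)^{1/2}\mu^\beta\le\lambda_q^{-0.007}.
\]
Hence every $h\in\cS$ satisfies $h_\alpha=O_\mu(\lambda\epsilon)$ and $h_t=O_\mu(\lambda^{3/2}\epsilon)$. Put
\[
\rho=(a\zeta)^{-2}(\lambda^{1/2}M_q,S_q),
\]
extended by zero. By \eqref{MSsup}, (P3) and (P4), we have $\rho\in\cS$ and $\rho=o(1)$.

Choose functions $\chi_1=\chi_3$ and $\chi_2=\chi_4$ of $\alpha$, of class $O_{\mu^{1-\beta}}(1)$, with $\chi_1^2+\chi_2^2=1$. Choose $\tilde\chi_j$ in the same class, equal to $1$ near the support of $\chi_j$, and supported in a union of disjoint arcs of length $O(\mu^{\beta-1})$. Such functions are obtained by rescaling a fixed partition of unity. Set
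\[
A_j=a\zeta\chi_jB_+\quad(j=1,2),\qquad A_j=a\zeta\chi_jB_-\quad(j=3,4).
\]
Given $\varpi\in\R^4$ near $\omega^*$, consider the six equations for $(k,B_+,B_-)$
\begin{equation}\label{implicit}
\omega_j(k,A,\sigma)-\lambda^{-1/2}cJk_j=\varpi_j,\qquad(a\zeta)^{-2}(\mathsf m,\mathsf s)(k,A,\sigma)=(0,1)+\rho .
\end{equation}
By Lemma \ref{lem:stokes}, they extend smoothly to $a\zeta=0$. When $a\zeta$, $\lambda^{-1/2}cJ$, $\rho$, $\sigma-1$ and $\varpi-\omega^*$ vanish, they reduce to $k=k^*$ and
\[
\mathsf m_+B_+^2+\mathsf m_-B_-^2=0,\qquad\tfrac34(B_+^2+B_-^2)=1 .
\]
Here $\mathsf m_\pm$ is a convex combination of the numbers $1/(2x_j)$ of sign $\pm$. So there is a unique solution with $B_\pm>0$. The Jacobian at this solution is block triangular and invertible, uniformly for $(\chi_1,\chi_2)$ on the unit circle. By the implicit function theorem, \eqref{implicit} defines $(k,B_\pm)$ as smooth functions of $\varpi$ and of parameters that all lie in $\cS$. We then have
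\begin{equation}\label{matched}
\lambda^{-1/2}\mathsf m=M_q,\qquad\mathsf s=S_q+a^2\zeta^2,\qquad\sum A_j^2=\tfrac43a^2\zeta^2(1+o(1)).
\end{equation}

\textbf{Step 3. Phases.} We solve the eikonal equations as evolutions in $\alpha$. On each arc supporting $\tilde\chi_j$, let $\int^\alpha$ denote integration from the centre of the arc. The operator
\[
\mathcal I_jh=\lambda^{-1/2}\tilde\chi_j\int^\alpha\partial_th
\]
maps $\cS$ to $\vartheta\cS$, because $\lambda^{-1/2}\mu^{3/2}=\vartheta\mu^{1-\beta}$. Define
\[
\varpi^{(0)}=\omega^*,\qquad\varpi^{(l+1)}_j=\omega_j^*-\mathcal I_j\big(Jk_j(\varpi^{(l)})\big).
\]
By induction, $\varpi^{(l+1)}-\varpi^{(l)}\in\vartheta^{l+1}\cS$. We fix $l=20$, so that $\vartheta^{l+1}\le\epsilon$, and from now on take $\varpi=\varpi^{(l)}$ in \eqref{implicit}. On each arc put
\[
\theta_j=-\lambda^{3/2}\omega_j^*t+\lambda\int^\alpha Jk_j .
\]
Then $k\in\cS$, $k=k^*+o(1)$ and $A\in a\cS$. Near the support of $\chi_j$,
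\begin{equation}\label{eikonal}
\partial_\alpha\theta_j=\lambda Jk_j,\qquad(\partial_t-c\partial_\alpha)\theta_j=-\lambda^{3/2}\big(\omega_j+O_\mu(\epsilon)\big).
\end{equation}

We shall use non-stationary phase in the following form. Let $0<|m|_1\le100$, and let $h=O_\mu(1)$ be supported in $\operatorname{supp}\chi_j$ for every $j$ with $m_j\neq0$. Then $he^{im\cdot\theta}=O_\lambda(1)$. By \eqref{nonres}, $\partial_\alpha(m\cdot\theta)$ has size $\lambda$ and the sign of $m\cdot k^*$. Each integration by parts gains $\mu/\lambda$. Hence
\begin{equation}\label{nonstat}
he^{im\cdot\theta}=\partial_\alpha^2O_\lambda(\lambda^{-2})+O_\lambda(\lambda^{-10}).
\end{equation}
For the same reason, if $m\cdot k^*<0$, the part of $he^{im\cdot\theta}$ with positive frequencies is $O_\lambda(\lambda^{-10})$.

\textbf{Step 4. Definition of $V$.} With $w,r$ from Lemma \ref{lem:stokes}, set
\[
\tilde W=\lambda^{-1}\tau w,\qquad\tilde R=\bar u\tilde W+\lambda^{-1/2}r .
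\]
We regard these as functions of $(t,\alpha,\theta)$, to be evaluated at $\theta=\theta(t,\alpha)$. They do not depend on $\theta_j$ outside the support of $\chi_j$, so the evaluation makes sense everywhere. The total derivatives
\[
\DD_\alpha=\partial_\alpha+\theta_\alpha\cdot\partial_\theta,\qquad\DD_t=\partial_t+\theta_t\cdot\partial_\theta
\]
commute, and $\av{\DD h}=\partial\av h$. For functions of $(t,\alpha,\theta)$, the notation $O_\mu$ also covers $\theta$-derivatives, at no cost. By \eqref{slowU} and \eqref{eikonal},
\begin{equation}\label{jets}
\begin{aligned}
\DD_\alpha\tilde W&=Z_\alpha w'+O_\mu(a\epsilon),\\
\DD_\alpha^2\tilde W&=\lambda JZ_\alpha w''+O_\mu(\lambda a\epsilon),\\
(\DD_t-c\DD_\alpha)\tilde W&=\lambda^{1/2}\tau\dot w+O_\mu(\lambda^{1/2}a\epsilon),\\
\DD_\alpha\tilde R&=\bar uZ_\alpha w'+\lambda^{1/2}Jr'+O_\mu(\lambda^{1/2}a\epsilon),\\
(\DD_t-c\DD_\alpha)\tilde R&=\lambda^{1/2}\bar u\tau\dot w+\lambda\dot r+O_\mu(\lambda a\epsilon).
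\end{aligned}
\end{equation}

The waves raise the mean level of the surface, and we compensate for this. Put
\[
h_0=\tfrac12\IM\av{\tilde W\,\overline{\DD_\alpha\tilde W}}\in a^2\lambda^{-1}\cS,\qquad W^\flat=-iZ_\alpha\Pi(h_0/J^2).
\]
The operator $\Pi$ loses at most a factor $\log\mu$ on the class $O_\mu$. Therefore
\begin{equation}\label{flat}
\IM(W^\flat\bar Z_\alpha)=-h_0,\quad W^\flat=O_\mu(a^2\lambda^{-1}\log\mu),\quad W^\flat_\alpha=O_\mu(a^2\epsilon\log\mu).
\end{equation}
We define $V$ to be $(W^\flat+\tilde W,\tilde R)$ with its positive frequencies removed. By Step 3, the removed part is $O_\lambda(\lambda^{-10})$, so its effect is negligible and we ignore it.

Property (i) is clear from the construction. For (ii), we have
\begin{gather*}
W_\alpha=Z_\alpha\sum A_je^{-i\theta_j}+o(a),\qquad\lambda^{1/2}\RE R=\sum A_j\omega_jk_j^{-2}\sin\theta_j+o(a),\\
\lambda^{-1/2}|D|\RE R=-\lambda^{-1/2}\IM R_\alpha=J\sum A_j\omega_jk_j^{-1}\sin\theta_j+o(a).
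\end{gather*}
So (ii) follows from \eqref{matched} and \eqref{nonstat}.

\textbf{Step 5. Slow errors.} Call an error $h$, in the component of order $e$, \emph{slow} if
\[
\|\Delta_\nu h\|_p\les\nu^ea^2\epsilon\log\mu\,(1\wedge\mu/\nu)^N .
\]
By (P2), $a^2\epsilon\log\mu\les\lambda_q^{-\kappa}\underline F_{q+1}$. By \eqref{F1}, slow errors may therefore be included in $\mathsf e$. Up to a factor $\log\mu$ in the bounds, the following errors are slow:
\begin{equation}\label{slowforms}
\partial_tO_\mu(\mu^{e-\frac32}a^2\epsilon),\qquad\partial_\alpha O_\mu(\mu^{e-1}a^2\epsilon),\qquad O_\mu(a^2\epsilon).
\end{equation}

Let $U^\sharp=U+(W^\flat,0)$. We claim that $\cE_\sigma(U^\sharp)-\cE_\sigma(U)$ equals $(-\partial_th_0,0)$ up to slow errors. First,
\[
\cK(U^\sharp)-\cK(U)=\partial_t\IM\big(W^\flat(\bar Z_\alpha+\tfrac12\bar W^\flat_\alpha)\big)-\partial_\alpha\IM\big(W^\flat(\bar Z_t+\tfrac12\bar W^\flat_t)\big).
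\]
By \eqref{slowU} and \eqref{flat}, this is $-\partial_th_0$ plus terms of the form \eqref{slowforms}. In $\cD_\sigma$, the bracket changes by $i\partial_\alpha(\varphi_tW^\flat)-i\partial_t(\varphi_\alpha W^\flat)$. This change, and those of the capillary and gravity terms, are also of the form \eqref{slowforms}. Finally $Q_\alpha^2/Z_\alpha$ changes by $hW^\flat_\alpha$, where $h=O_\mu(\mu^{1-2\beta})$ is holomorphic. Truncating $W^\flat$ to $|k|\les\nu$ gives $\|\Delta_\nu(hW^\flat_\alpha)\|_p\les\nu\|h\|_\infty\|W^\flat\|_\infty$, with rapid decay for $\nu>\mu$. So this term is slow too.

It remains to study
\[
\mathcal G(t,\alpha,\theta)=\cE_\sigma(U^\sharp+(\tilde W,\tilde R))-\cE_\sigma(U^\sharp),
\]
computed with the total derivatives. Its $m$-th Fourier coefficient in $\theta$ is supported in $\operatorname{supp}\chi_j$ whenever $m_j\ne0$. The harmonics with $|m|_1>100$ arise only from terms of degree at least $101$ in the amplitudes. Their sum is $O(\lambda a^{101})$, which is negligible.

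\textbf{Step 6. The nonzero harmonics.} We claim that the component of order $e$ of $\mathcal G$ is $O_\mu(\lambda^ea\epsilon)$. Gravity contributes $O_\mu(a)$, which is smaller. Without gravity, $\lambda^{-1/2}\cK$ and $\lambda^{-1}\cD_\sigma$ are fixed smooth functions of $\sigma$ and
\[
Z_\alpha,\quad\lambda^{-1/2}Z_t,\quad\lambda^{-1/2}Q_\alpha,\quad\lambda^{-1}\varphi_t,\quad\lambda^{-1}Z_{\alpha\alpha}.
\]
The wave changes these arguments by $O_\mu(a)$. So, at the cost of an error of the claimed size, we may drop the remainders in \eqref{jets}, and we may change the arguments of the background by $O_\mu(\epsilon)$. By \eqref{slowU}, \eqref{kinematic} and \eqref{flat}, we may thus replace $U^\sharp$ by $U$, $Z_{\alpha\alpha}$ by $0$, and $Z_t$ by $u+cZ_\alpha$.

Let $D=\partial_t-c\partial_\alpha$, which can be used in place of $\partial_t$ in the brackets and in $\cK$. With hats denoting the perturbed quantities, we are left with
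\begin{gather*}
\hat Z_\alpha=Z_\alpha(1+w'),\qquad D\hat Z=u+\lambda^{1/2}\tau\dot w,\qquad\hat Z_{\alpha\alpha}=\lambda JZ_\alpha w'',\\
\hat Q_\alpha=\bar u\hat Z_\alpha+\lambda^{1/2}Jr',\qquad D\hat\varphi=D\varphi-|u|^2+\RE(\bar uD\hat Z)+\lambda\RE\dot r .
\end{gather*}
Substituting in \eqref{KD} and collecting the powers of $u$ gives
\[
\hat\cK=\lambda^{1/2}J\mathsf K,\qquad\hat\cD_\sigma=\lambda Z_\alpha\mathsf D+\lambda^{1/2}Ju\mathsf K+i\big(D\varphi-\tfrac12|u|^2\big)Z_\alpha(1+w').
\]
This is the Euclidean, Galilean and scaling invariance of the system. Now subtract the value at $w=r=0$. We have $(\mathsf K,\mathsf D)=O_\mu(a^{101})$, and $D\varphi-\frac12|u|^2=O_\mu(\lambda\epsilon)$ by \eqref{slowU}. The claim follows.

By \eqref{nonstat}, up to a negligible error, each harmonic with $0<|m|_1\le100$ has blocks bounded in $L^p$ by
\[
C\lambda^ea\epsilon\min\{(\nu/\lambda)^2,(\lambda/\nu)^N\}\les\nu^e\,\lambda^\gamma a\epsilon\,F_{q+1}(\nu).
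\]
By (P1), $\lambda^\gamma a\epsilon\le\lambda_q^{-\kappa}$. So these harmonics may be included in $\mathsf e$.

\textbf{Step 7. The mean.} Terms that are linear in $(\tilde W,\tilde R)$ have mean zero. The increment of $Q_\alpha^2/Z_\alpha$ also has mean zero, since it is a convergent series of harmonics with $m\cdot k^*<0$. The mean of the gravity term is $O(a^2/\lambda)$, which is negligible. Let $\tilde\varphi=\RE\tilde R$, and let $\tilde\tau$ be the unit vector in the direction of $Z^\sharp_\alpha+\DD_\alpha\tilde W$. What remains of $\av{\mathcal G}$ is exactly
\[
\big(\partial_th_0+\partial_\alpha I_1,\ \ \partial_tI_2+\partial_\alpha(I_3+I_4)\big),
\]
where
\begin{align*}
I_1&=-\tfrac12\IM\av{\tilde W\,\overline{\DD_t\tilde W}},&I_2&=i\av{\tilde\varphi\,\DD_\alpha\tilde W},\\
I_3&=-i\av{\tilde\varphi\,\DD_t\tilde W},&I_4&=-\sigma\av{\tilde\tau-\tau^\sharp}.
\end{align*}
We insert \eqref{jets} and $\tilde\varphi=\lambda^{-1/2}\RE r+\lambda^{-1}\RE(\bar u\tau w)$, and use \eqref{impulse} and \eqref{matched}. Note that $(|u|+|c|)a^2/\lambda\les\mu^{-1/2}a^2\epsilon$. We obtain
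\begin{align*}
I_1&=M_q+O_\mu(\mu^{-1/2}a^2\epsilon),\\
I_2&=Z_\alpha M_q+O_\mu(\mu^{-1/2}a^2\epsilon),\\
I_3&=-i\tau\av{\dot w\RE r}+(u-cZ_\alpha)M_q+O_\mu(a^2\epsilon),\\
I_4&=\sigma\tau\Big\langle1-\frac{1+w'}{|1+w'|}\Big\rangle+O_\mu(a^2\epsilon).
\end{align*}
In the last line the error is quadratic in $a$ because $\av{\DD_\alpha\tilde W}=\av{w'}=0$. Since $M_q=O_\mu(a^2\lambda^{-1/2})$, \eqref{kinematic} gives
\[
I_3+I_4=\tau(S_q+a^2\zeta^2)+(2u-Z_t)M_q+O_\mu(a^2\epsilon).
\]
All these errors are of the form \eqref{slowforms}. The term $\partial_th_0$ cancels the one found in Step 5. Comparing with \eqref{control}, we obtain (iii).
\end{proof}

\section{Construction of the weak solutions}\label{s:fix}

\subsection{The fixed point}
Fix a smooth $\zeta_*\ge0$ with $\zeta_*=0$ on $(-\infty,\frac12]$ and $\zeta_*=1$ on $[1,\infty)$. Fix smooth profiles $\pi^0,\pi^1\ge0$ that are constant on $(-\infty,0]$, at least $1$ on $(-\infty,3]$, and zero on $[4,\infty)$. We also require
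\[
\pi^0=\pi^1\text{ on }(-\infty,\tfrac12],\qquad\pi^0(\tfrac14)=2,\qquad\pi^0=1\text{ on }[\tfrac12,1],\qquad\pi^1(1)=2 .
\]
For each sequence $\iota=(\iota_q)_{q\ge2}$ in $\{0,1\}$ with $\iota_2=0$, put
\[
\zeta_q(t)=\zeta_*(\mu_{q-1}^{3/2}t)\,\pi^{\iota_q}(t/T),\qquad\sigma_q=1-\sum_{j>q}a_j^2\zeta_j^2 .
\]
Thus the trains are switched on one after the other, the shorter ones first. The function $\sigma_q$ is the surface tension felt at scale $\lambda_q$, once the stress of all shorter trains is taken into account. For $t\ge\mu_q^{-3/2}$ it coincides with
\[
\tilde\sigma_q=1-\sum_{j>q}a_j^2\pi^{\iota_j}(t/T)^2=1+O_{\mu_0}(\mu_0^{-\beta}).
\]

Let $\mathbb B$ be the set of $f\in\cY$ supported in $[0,4T]$ with $\|f\|_\cY\le1$. It is convex and compact in $H^{-5}(\R\times\T)$. Given $f\in\mathbb B$, define $v_q,M_q,S_q$ by Lemma \ref{lem:param} and \eqref{bands}, and set
\[
U_1=U^0+v_1,\qquad U_{q+1}=U_q+V_{q+1}+v_{q+1}.
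\]
Here $V_{q+1}$ is given by Proposition \ref{prop:wave} for the data $U_q,M_q,S_q,\tilde\sigma_{q+1},\zeta_{q+1}$.

This recursion is legitimate. Suppose that $V_2,\dots,V_q$ have been constructed, and let $0\le\varsigma\le1$. Use \eqref{U0} for $U^0$, Proposition \ref{prop:wave}(i) for the $V_j$, and (A1), (A5) and \eqref{F1} for $v$. Then the left side of \eqref{background} for $U_q-\varsigma v_q$ is at most
\begin{equation}\label{improved}
C\nu^{-\beta-\delta}(1\wedge\lambda_q/\nu)^{10N},
\end{equation}
with $C$ independent of $q$. Since $\nu\ge\mu_0$, the state $U_q-\varsigma v_q$ is a background at scale $\lambda_q$ when $\lambda_0$ is large.

\begin{prop}\label{prop:fix}
If $\lambda_0$ is large, then for every $\iota$ there is $f\in\mathbb B$ with the following properties. The sequence $\cE_{\sigma_q}(U_q)-\cE_1(U^0)$ is bounded in $\cY$. It converges in the sense of distributions, and its limit vanishes for $t<T$. Moreover $f$ can be chosen so that the restrictions of $f$ and of the $U_q$ to $\{t<T/2\}$ do not depend on $\iota$.
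\end{prop}

\begin{proof}
On the supports of $v_q$ and $V_q$ we have $\sigma_q=\tilde\sigma_q$. Also
\[
\cE_{\sigma_q}(U)=\cE_{\sigma_{q+1}}(U)+\cC(U)(0,a_{q+1}^2\zeta_{q+1}^2).
\]
So if $\mathsf e_q$ denotes the error in Proposition \ref{prop:wave}(iii), then
\[
\cE_{\sigma_{q+1}}(U_q+V_{q+1})-\cE_{\sigma_q}(U_q)=\cC(U_q)(M_q,S_q)+\mathsf e_q .
\]
Put $\mathsf e_0=(0,(1-\sigma_1)\tau^0_\alpha)$ and
\begin{align*}
\mathcal B_j&=\int_0^1\big(\cE'_{\tilde\sigma_j}(U_j-\varsigma v_j)-\cE_1'(U^*)\big)v_j\,d\varsigma,\\
\mathcal B_j'&=\big(\cC(U_j)-\cC(U^*)\big)(M_j,S_j).
\end{align*}
Telescoping gives
\begin{multline}\label{telescope}
\cE_{\sigma_q}(U_q)-\cE_1(U^0)=\cE_1'(U^*)\sum_{j\le q}v_j+\cC(U^*)\sum_{j<q}(M_j,S_j)\\
+\mathsf e_0+\sum_{1\le j\le q}\mathcal B_j+\sum_{1\le j<q}(\mathcal B'_j+\mathsf e_j).
\end{multline}
The first two terms on the right are $O(1)$ in $\cY$. By \eqref{LpY} and Proposition \ref{prop:para}, $\mathsf e_0$ and the sums of the $\mathcal B_j$ and $\mathcal B_j'$ are $O(\lambda_0^{-\kappa})$.

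Suppose that $\sum_{1\le j<q}\|\mathsf e_j\|_\cY\le1$. Then \eqref{telescope} gives the hypothesis of Proposition \ref{prop:wave}(iii), with a constant independent of $q$. Hence $\|\mathsf e_q\|_\cY\les\lambda_q^{-\kappa}$. For large $\lambda_0$, this bound follows for all $q$ by induction. In particular \eqref{telescope} is bounded in $\cY$.

Define
\[
\mathcal T_\iota f=-\mathcal Lf-\mathsf e_0-\sum_{j\ge1}(\mathcal B_j+\mathcal B'_j+\mathsf e_j).
\]
It is supported in $[0,4T]$ and has norm $O(\lambda_0^{-\kappa})$, so $\mathcal T_\iota$ maps $\mathbb B$ into itself. By Lemma \ref{lem:param}, the limit of \eqref{telescope} equals $f-\mathcal T_\iota f$ for $t<T$.

The map $\mathcal T_\iota$ is continuous. Indeed, if $f_n\to f$ in $\mathbb B$, then each $v_q,M_q,S_q$ converges in $C^\infty$. Hence so do each $V_q$ and each term of the series. By Proposition \ref{prop:para} and the bound on $\mathsf e_j$, the series converges uniformly on $\mathbb B$ after applying any $\Delta_\nu$. On $\mathbb B$, convergence of all blocks implies convergence in $H^{-5}$. Schauder's theorem now gives a fixed point.

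Let $f^0$ be a fixed point for $\iota=0$. All our operations are causal, and the functions $\zeta_q,\sigma_q,\tilde\sigma_q$ do not depend on $\iota$ for $t\le T/2$. Hence every $\mathcal T_\iota$ preserves the nonempty compact convex set $\{f\in\mathbb B:f=f^0\text{ for }t<T/2\}$. We take a fixed point in that set.
\end{proof}

\subsection{Proof of Theorem \ref{thm:branch}}
Take $f$ from Proposition \ref{prop:fix}. By \eqref{improved} and (A2), $U_q-U^*$ is bounded in $\mathscr C^{1+\beta+\delta}\times\mathscr C^{\frac12+\beta+\delta}$, uniformly in $q$ and $\lambda_0$. The sequence $U_q$ converges uniformly to
\[
U_\infty=U^0+v+\sum_{q\ge2}V_q .
\]
This state equals $U^0$ for $t\le0$, and $U_\infty-U^0=o(1)$ in sup norm. Let $(\eta_q,\psi_q)$ and $(\eta,\psi)$ be the motions described by $U_q$ and $U_\infty$. They are bounded in $\cZ^{\beta+\delta}$. By interpolation, $(\eta_q,\psi_q)\to(\eta,\psi)$ in $C([-T,T];\cZ^\beta)$, and properties (1) and (2) hold for large $\lambda_0$.

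\emph{The limit is a weak solution.} Let $\Theta,\Xi$ be test functions supported in $\{|t|<T\}$. By \eqref{residuals} and Lemma \ref{lem:conf}, the residuals of $(\eta_q,\psi_q)$ with tension $\sigma_q$ are
\begin{gather*}
\iint\cK(U_q)\,\Theta(t,Z_q)\,d\alpha\,dt,\\
\iint\Big(\cD_{\sigma_q}(U_q)\cdot\Xi(t,Z_q)+\cK(U_q)\,\varphi_q\,(\dive\Xi)(t,Z_q)\Big)d\alpha\,dt .
\end{gather*}
The factors multiplying $\cK$ are bounded in $\mathscr C^{\frac12+\beta}$, and the one multiplying $\cD_{\sigma_q}$ is bounded in $\mathscr C^{1+\beta}$. They converge uniformly, and they are supported in a fixed compact subset of $\{|t|<T\}$, where $\cE_1(U^0)=0$.

By Proposition \ref{prop:fix}, the blocks of the component of order $e$ of $\cE_{\sigma_q}(U_q)-\cE_1(U^0)$ are $O(\nu^{e-\gamma})$ in $L^p$. So the Littlewood-Paley expansions of the pairings are dominated by $\sum_\nu\nu^{-\gamma-\beta}$, and we may pass to the limit. The limit of \eqref{telescope} vanishes for $t<T$, so both residuals tend to zero. Since $\sigma_q\to1$ uniformly and the terms of \eqref{mass}--\eqref{momentum} are continuous, $(\eta,\psi)$ is a weak solution.

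\emph{The solutions are rough and distinct.} Let $\Pi_q$ be the projection on the frequencies $|k|\ge\lambda_q^{1-\delta}$, and consider $\Pi_q\partial_\alpha Z_\infty(t)$ in $L^2(\T)$. The contribution of $U^0$ and of the $V_j$ with $j<q$ is $o(a_q)$, by smoothness. That of the $V_j$ with $j>q$ is $O(a_{q+1})$, and that of $v$ is $O(\lambda_q^{-\gamma+})$. Proposition \ref{prop:wave}(ii) therefore gives, uniformly in $q\ge2$ and $t$,
\begin{equation}\label{detect}
\|\Pi_q\partial_\alpha Z_\infty(t)\|_{L^2}^2=\tfrac43a_q^2\Big(\zeta_q(t)^2\int J^{*2}+o(1)\Big).
\end{equation}
The surface determines its conformal parametrization up to a translation of $\alpha$, and the left side is invariant under translations. At $t=T$ we have $\zeta_q=1+\iota_q$. So different sequences $\iota$ give different surfaces, and there are uncountably many solutions.

Finally let $0<t\le T$, so that $\zeta_q(t)\ge1$ for large $q$. If $\eta(t)$ were in $C^{1+2\beta}$, then $\partial_\alpha Z_\infty(t)$ would be in $C^{2\beta}$, by the Kellogg-Warschawski theorem \cite[Theorem 3.6]{Po}. The left side of \eqref{detect} would then be $O(\lambda_q^{-3\beta})$ as $q\to\infty$, a contradiction. \qed

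\subsection{Proof of Theorem \ref{thm:diss}}
We apply the construction to still water, $U^0=(\alpha,0)$. For $t>0$ the surface is not flat, by Theorem \ref{thm:branch}(3), so $\cH(t)>0$. Reversing time and extending by zero proves (1).

For (2), write $U_\infty=(\alpha+W,R)$. Since $W$ is holomorphic and $W_\alpha=o(1)$, we have
\[
\int(|1+W_\alpha|-1)\,d\alpha=(\tfrac14+o(1))\int|W_\alpha|^2d\alpha .
\]
The kinetic energy is $\frac12\int\RE R\,|D|\RE R\,d\alpha$, and the gravitational energy is $O(\mu_0^{-2})$. In $\dot H^1\times\dot H^{1/2}$, the difference between $(W,R)$ and $V_2$ is $O(a_3+\lambda_1^{-\gamma+})=o(a_2)$. So Proposition \ref{prop:wave}(ii) gives
\[
\cH(t)=\tfrac{4\pi}3a_2^2\big(\zeta_2(t)^2+o(1)\big),
\]
uniformly in $t$ and $\iota$. Here $\zeta_2(T/4)=2$, and $\zeta_2=1$ on $[T/2,T]$.

All the solutions coincide on $[0,T/2]$. Let $t_0$ be a point of this interval where their common energy, which is continuous, is largest. Then $\cH(t)\le\cH(t_0)$ on $[t_0,T]$ and $\cH(T)<\frac12\cH(t_0)$, for every $\iota$. It remains to take $t_0$ as the origin of time. \qed

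\section{Conservation of energy}\label{s:cons}

We prove Theorem \ref{thm:cons} by the commutator method of \cite{CET}. We may assume that $I$ is compact. Fix $\varepsilon>0$ with $2\varepsilon<\beta-\frac12$. Write $\mathsf u=(\eta,\psi)$ and $\mathsf G(\mathsf u)=G(\eta)\psi$. A subscript $\ell$ denotes convolution in $x$ with a standard mollifier $\varrho_\ell$ at scale $\ell$.

By Lemma \ref{lem:DN}, the velocity is continuous up to the surface. So by Lemma \ref{lem:ZCS}, $\mathsf u$ solves \eqref{ww} with the classical $\cN$. On smooth functions, $\delta\cH/\delta\psi=\mathsf G$ and $\delta\cH/\delta\eta=\mathsf F:=g\eta+H+\cN$. Hence
\begin{multline}\label{dH}
\frac d{dt}\cH(\mathsf u_\ell)=\int\mathsf F(\mathsf u_\ell)\big[\mathsf G(\mathsf u)_\ell-\mathsf G(\mathsf u_\ell)\big]dx\\
-\int\mathsf G(\mathsf u_\ell)\big[\mathsf F(\mathsf u)_\ell-\mathsf F(\mathsf u_\ell)\big]dx .
\end{multline}

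Let $\mathsf u^z=\mathsf u(\cdot-z)$. Since $\mathsf G$ commutes with translations and $\int\varrho_\ell(z)(\mathsf u^z-\mathsf u_\ell)dz=0$,
\[
\mathsf G(\mathsf u)_\ell-\mathsf G(\mathsf u_\ell)=\int\varrho_\ell(z)\big[\mathsf G(\mathsf u^z)-\mathsf G(\mathsf u_\ell)-\mathsf G'(\mathsf u_\ell)(\mathsf u^z-\mathsf u_\ell)\big]dz .
\]
For $|z|\le\ell$, the norms in $C^{1+\varepsilon}$ of $\eta^z-\eta_\ell$ and $\psi^z-\psi_\ell$ are $O(\ell^{\beta-\varepsilon})$ and $O(\ell^{\beta-\frac12-\varepsilon})$. As $\mathsf G$ is linear in $\psi$, Lemma \ref{lem:DN} shows that the commutator is $O(\ell^{2\beta-\frac12-2\varepsilon})$. Moreover $\mathsf F(\mathsf u_\ell)=O(\ell^{\beta-1})$. So the first integral in \eqref{dH} is $O(\ell^{3\beta-\frac32-2\varepsilon})$.

In the second integral, $\mathsf G(\mathsf u_\ell)$ is bounded, and $\cN(\mathsf u)_\ell-\cN(\mathsf u_\ell)\to0$ uniformly. The gravity terms cancel. By the same Taylor argument, the commutator for $H$ is the divergence of a term of size $O(\ell^{2\beta})$. We integrate by parts and use
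\[
\nabla\mathsf G(\mathsf u_\ell)=\mathsf G'(\mathsf u_\ell)\nabla\mathsf u_\ell=O(\ell^{\beta-\frac32-\varepsilon}).
\]
Altogether, the right side of \eqref{dH} tends to zero uniformly as $\ell\to0$. Since $\cH(\mathsf u_\ell)\to\cH(\mathsf u)$, the energy is constant. \qed

\appendix
\section{Littlewood-Paley decomposition and technical results}\label{s:app}

\subsection{Anisotropic decomposition}
Let $\chi_0\in C_c^\infty(-2,2)$ be even and equal to $1$ on $[-1,1]$. Let $\Delta_{\le\nu}$ be the Fourier multiplier on $\R\times\T$ with symbol $\chi_0(\nu^{-3/2}\Omega)\chi_0(\nu^{-1}k)$. We put $\Delta_{\mu_0}=\Delta_{\le\mu_0}$, and $\Delta_\nu=\Delta_{\le\nu}-\Delta_{\le\nu/2}$ for $\nu=2\mu_0,4\mu_0,\dots$

Let $\varrho\in C_c^\infty((1,2)\times\R)$ be real, with integral one and with vanishing moments of orders $1$ to $10N$. Let $P_\nu$ be convolution with $\nu^{5/2}\varrho(\nu^{3/2}t,\nu\alpha)$. It is causal and preserves holomorphy. It turns a support $[t_1,t_2]$ into a subset of $[t_1+\nu^{-3/2},t_2+2\nu^{-3/2}]$.

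The following facts are standard, and their constants do not depend on $\mu_0$. See \cite[Chapter 2]{BCD} for the isotropic versions, whose proofs carry over. Below, $L$ is arbitrary.
\begin{enumerate}
\item[(A1)] (Bernstein) For $1\le r\le\infty$, $\|\partial^j\Delta_\nu f\|_r\les\nu^{|j|}\|\Delta_\nu f\|_r$. Also $\|\Delta_\nu f\|_\infty\les\nu^{5/(2p)}\|\Delta_\nu f\|_p\le\nu^\delta\|\Delta_\nu f\|_p$. If $f=O_\lambda(1)$ with $\lambda\ge\mu_0$, then $\|\Delta_\nu f\|_\infty\les(1\wedge\lambda/\nu)^L$. The same bound holds in $L^p$ if $f$ is supported in $[0,4T]$.
\item[(A2)] For $0<s<\frac32$, $s\ne1$, let $\mathscr C^s$ be the space of bounded functions that are uniformly $C^s$ in $\alpha$ and $C^{2s/3}$ in $t$. Then $\|f\|_{\mathscr C^s}\les\sup_\nu\nu^s\|\Delta_\nu f\|_\infty$. Conversely, $\|\Delta_\nu f\|_\infty\les\nu^{-s}\|f\|_{\mathscr C^s}$ for $\nu>\mu_0$.
\item[(A3)] (Marcinkiewicz, \cite[Chapter IV]{St}) Suppose that a symbol $m$ satisfies $|(\Omega\partial_\Omega)^i(k\partial_k)^lm|\les\nu^r$ on the spectrum of each $\Delta_\nu$, for $0\le i,l\le1$. Then the multiplier maps $\cX^s$ to $\cX^{s-r}$. This applies to $\Pi$ with $r=0$.
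\item[(A4)] Let $\mathcal A$ be multiplication by a function $O_{\mu_0}(1)$, or composition with a fixed diffeomorphism of circles, or an operator in $\alpha$ with a fixed smooth kernel. Then $\|\Delta_\nu\mathcal A\Delta_{\nu'}\|_{L^p\to L^p}\les\min(\nu/\nu',\nu'/\nu)^L$. Since $F(\nu)/F(\nu')\le\max(\nu/\nu',\nu'/\nu)^N$, the operator $\mathcal A$ is bounded on each $\cX^s$.
\item[(A5)] For $\lambda\ge\mu_0$ and $1\le r\le\infty$,
\begin{align*}
\|\Delta_\nu P_\lambda f\|_r&\les(1\wedge\lambda/\nu)^L\|\Delta_\nu f\|_r,\\
\|\Delta_\nu(1-P_\lambda)f\|_r&\les(1\wedge\nu/\lambda)^{10N}\|\Delta_\nu f\|_r .
\end{align*}
\end{enumerate}

\subsection{The Dirichlet-Neumann operator in H\"older spaces}

\begin{lemm}\label{lem:DN}
Let $0<\varepsilon<1$ and $\eta,\psi\in C^{1+\varepsilon}(\T^d)$. Then $u$ is of class $C^\varepsilon$ up to the surface. The map $(\eta,\psi)\mapsto G(\eta)\psi$ is smooth from $C^{1+\varepsilon}\times C^{1+\varepsilon}$ to $C^\varepsilon$, and its derivatives are bounded on bounded sets.
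\end{lemm}

\begin{proof}
The function $\tilde\phi(x,z)=\phi(x,z+\eta(x))$ solves $\dive(\mathbf A\nabla\tilde\phi)=0$ in $\{z<0\}$. Here $\mathbf A$ is an elliptic matrix that is polynomial in $\nabla\eta$, and $G(\eta)\psi=e_z\cdot\mathbf A\nabla\tilde\phi|_{z=0}$.

Consider more generally $\dive(\mathbf A\nabla\tilde\phi)=\dive\mathbf h$ with boundary value $\psi$. The energy estimate and the local Schauder estimates in divergence form \cite[Section 8.11]{GT} give
\[
\|\nabla\tilde\phi\|_{L^2\cap C^\varepsilon}\le C(\|\nabla\eta\|_{C^\varepsilon})\big(\|\mathbf h\|_{L^2\cap C^\varepsilon}+\|\psi\|_{C^{1+\varepsilon}}\big).
\]
A Neumann series then shows that $\nabla\tilde\phi$ is analytic in $\mathbf A\in C^\varepsilon$, with bounds that are uniform for $\eta$ in bounded sets.
\end{proof}

\end{document}
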